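# Random matrices: The local law of the determinant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A_n$ be an $n$ by $n$ matrix of independent random signs. We determine the law of the integer $2^{1-n}\det A_n$ up to an error that tends to zero in total variation. More precisely,
$$\sum_{x\neq0}\big|\mathbf P(\det A_n=2^{n-1}x)-S(x)f_n(x)\big|\to0,$$
where $f_n$ is an explicit log-normal density and $S(x)$ is an explicit product over the prime powers in $x$.

## 1. Introduction

Let $A_n$ be an $n$ by $n$ *sign matrix*: its entries are independent and uniform on $\{-1,1\}$. Subtracting the first row from the others shows that
$$D_n:=2^{1-n}\det A_n$$
is an integer. For $n\ge3$ it has the law of the determinant of a uniformly random $0/1$ matrix of size $n-1$. We ask for the probability that $D_n$ takes a given value.

The value zero has received the most attention. Komlós [9] proved that $\mathbf P(D_n=0)\to0$, and Kahn, Komlós and Szemerédi [7] obtained an exponential bound. Tikhomirov [23] found the exponential rate, and Hu, Song and Wu [5] recently obtained the asymptotic.

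The size of $D_n$ is also understood. Tao and Vu [22] found the leading order of $\log|D_n|$. Nguyen and Vu [13] proved that
$$\frac{\log|D_n|-\mu_n}{\sigma_n}\to\mathbf N(0,1),\qquad \mu_n:=\log\frac{\sqrt{(n-1)!}}{2^{n-1}},\quad \sigma_n^2:=\frac12\log n.\tag{1.1}$$
Weaker moment assumptions and optimal rates for (1.1) are in [1, 10]. On the arithmetic side, Maples [11], Wood [25], and Nguyen and Wood [14] showed that cokernels of random integer matrices follow the Cohen–Lenstra heuristics. In particular, the limiting law of $D_n$ modulo each fixed integer is known.

These results describe the leading digits and the last digits of a number with about $n\log n$ digits. The others are hard to reach by exposing a single row, which carries only $n$ bits. Even the assertion that $D_n$ takes superexponentially many values appears as a conjecture in Vu's survey [24]; Shah [20] constructed an interval of $\Omega(2^n/n)$ values.

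We show that the leading digits and the small primes account for the whole law. For $x\ne0$ put
$$f_n(x):=\frac{1}{2\sqrt{2\pi}\,\sigma_n|x|}\exp\Big(-\frac{(\log|x|-\mu_n)^2}{2\sigma_n^2}\Big),$$
$$S(x):=\prod_{j\ge2}\zeta(j)^{-1}\prod_{p^e\|x}\ \prod_{i=1}^e(1-p^{-i})^{-1}.$$

**Theorem 1.1 (Main theorem).** *As $n\to\infty$,*
$$\sum_{x\in\mathbf Z\setminus\{0\}}\big|\mathbf P(D_n=x)-S(x)f_n(x)\big|\to0.$$

Thus $\mathbf P(D_n=x)=(1+o(1))S(x)f_n(x)$ outside a set of integers of $f_n$-weight $o(1)$. Statements about random integers can now be transferred to determinants, even when they depend on very large prime factors.

**Corollary 1.2.** *Let $F$ be a bounded function on the positive integers. Suppose that for every $d\geq1$ the function $x\mapsto F(dx)$ has the same mean value $M$. Then $\mathbf E F(|D_n|)\to M$. In particular:*

1. *$|D_n|$ avoids any fixed set of density zero with probability tending to one.*
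2. *The number of prime factors of $D_n$, with multiplicity, is even with probability tending to $1/2$.*
3. *All prime factors of $D_n$ are at most $|D_n|^{1/u}$ with probability tending to Dickman's function $\rho(u)$.*

Theorem 1.1 is an $\ell^1$ statement with no rate. It does not give the asymptotic at every individual $x$, or the probability that $D_n$ is prime.

The proof follows the entropy of a family of minors as the matrix grows. It uses the sumset calculus for entropy [8, 21], with a treatment of dilates suggested by Bukh [2], and the pinning argument of [12, 15]. The principle that entropy either grows or is saturated is familiar from Hochman's work [4]. In the Appendix we adapt the net argument of Rudelson and Vershynin [16] and the treatment of large primes by Nguyen and Wood [14].

**Notation.** We write $\ell=\log n$ and $e(\theta)=e^{2\pi i\theta}$. The relation $X\lesssim Y$ means $X\le\ell^{O(1)}Y$. For a vector $v$, $|v|$ is its length and $\|v\|$ is its distance to the nearest integer vector. Entropy and mutual information are denoted by $H$ and $I$. We fix
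$$Q=\exp(n^{0.01}),\qquad\alpha=\lfloor n^{0.002}\rfloor,\qquad\beta=\sqrt\alpha,\qquad T=\lfloor\alpha^{1.1}\rfloor,$$
$$L_m=\log(2^{-m}\sqrt{m!}),\qquad L=L_n.$$
An event is *very likely* if it has probability $1-O(n^{-10})$. All entropies and averaged logarithms below are $O(n^2)$, so we ignore the failure of very likely events; it changes them by $o(1)$. The *normalized* determinant of an $s$ by $s$ sign matrix is its determinant divided by $2^{s-1}$.

## 2. Our approach and main lemmas

The main step is to show that the law of $D_n$ is almost invariant under large shifts.

**Theorem 2.1 (Invariance under shifts).** *Fix $q_0\ge2$. Uniformly over multiples $h$ of $q_0!$ with $|h|\le e^{L-\alpha}$,*
$$d_{TV}(D_n,D_n+h)=O(1/\log q_0)+o(1).$$

After this, only the leading $O(\alpha)$ digits of $D_n$ and its residue modulo $q_0!$ matter. We find their joint law in Section 7.

Theorem 2.1 rests on an entropy estimate. Let $R$ consist of the first $n-2$ rows of $A_n$. For $s,t\in\mathbf R^n$ put
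$$\omega(s,t):=2^{3-n}\det(R;s;t),\qquad z(t):=(\omega(t,e_1),\omega(t,e_2)).$$
Each $z(e_j)$ is a pair of normalized minors. It has room for about $L$ units of entropy beyond the previous pairs, and we show that it uses almost all of this room.

**Lemma 2.2 (Entropy of minors).** *For $3\le j\le\alpha$,*
$$H\big(z(e_j)\mid z(e_1),\dots,z(e_{j-1})\big)\ge L-\alpha^{0.7}.$$

Here is the idea. When the matrix grows by one row or column, the entropy of a suitable family of minors changes by the difference between two entropies: that of a linear form at a random sign vector, and that of the same form at a unit vector. If this gain is small, the form has small doubling. It then has almost as much entropy as at a vector with large random entries, where its entropy is at least about $L$. So the gain stays large until the entropy is almost maximal.

We need three lemmas about the kernel of a sign matrix, proved in the Appendix. In them, $R$ is an $(n'-k)$ by $n'$ sign matrix with $n/2\le n'\le2n$ and $1\le k\le n^{0.1}$. We put $\mathcal K=\ker R\cap\mathbf Z^{n'}$, and $X$ is an independent sign vector. For $a\in\mathcal K$ the number $a\cdot X$ is even, since $a$ is orthogonal to a sign vector.

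**Lemma 2.3 (Structure of the kernel).** *With probability $1-\exp(-n^{\Omega(1)})$ the following hold. Here $\kappa$ is any vector of $\ker R$ with $|\kappa|\le Q$.*

*(a) $\|\kappa\|\ge\min(|\kappa|,n^{0.03})$. In particular, nonzero vectors of $\mathcal K$ are longer than $Q$.*

*(b) If $q\le Q$ and $a\in\mathcal K\setminus q\mathcal K$, then $\|a/q+\kappa\|\ge n^{0.03}$.*

*(c) If $p>Q$ is prime and $a\in\mathcal K\setminus p\mathcal K$, then $\mathbf P_X(p\mid a\cdot X)\le2n^{-20}$.*

*(d) Unit vectors of $\ker R$ have coordinates $O(n^{-1/4})$.*

Let $g(R)$ be the greatest common divisor of the normalized maximal minors of $R$.

**Lemma 2.4 (Common divisors).** *We have $\mathbf E\log g(R)=O(2^{-k})+o(1)$. If $x,x'$ are the normalized determinants of two square sign matrices of size $n'$ that differ by resampling one row or column, then $\mathbf E\log\gcd(x,x')=O(1)$.*

**Lemma 2.5 (Local central limit theorem).** *Let $k\le n^{0.01}$, let $R$ satisfy Lemma 2.3, and let the columns of $V$ be an orthonormal basis of $\ker R$. Let $Z\in\mathbf R^k$ be an independent centered Gaussian vector with covariance between $Q^{-1}I$ and $n^{-2}I$. Then $V^TX+Z$ is within $O(n^{-0.02})$ of a standard Gaussian vector in total variation. Moreover:*

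*(a) The same holds for $X=(N/s)^{1/2}\sum_{l\le s}\pm e_{i_l}$. Here $n'\le N\le2n$ and $N\le s\le2N$, the signs and the indices $i_l\in[N]$ are independent and uniform, and $e_i=0$ for $i>n'$.*

*(b) Let $X$ be a sign vector, fix $q$, and let $a_1,\dots,a_k$ be a basis of $\mathcal K$. Jointly, $V^TX+Z$ and $(a_i\cdot X/2\bmod q)_i$ are within $O(n^{-0.02})$ of a standard Gaussian vector and an independent uniform vector.*

Finally, let $M$ be a square sign matrix of size $m\asymp n$, with normalized determinant $x$. Very likely $M$ has norm $O(\sqrt n)$ and $M^{-1}$ has norm at most $n^{11}$ [16]. Also,
$$L_m-O(\ell^4)\le\mathbf E\log|x|\le L_m+O(1).\tag{2.1}$$
The upper bound follows from $\mathbf E\det M^2=m!$. For the lower bound, write $|\det M|$ as a product of distances, as in [13]. In codimension $k\ge\ell^3$, the squared distance divided by $k$ has mean $1$ and variance at most $2/k$. It exceeds $1/2$ except with probability $e^{-\Omega(k)}$ [18], so its logarithm has mean at least $-O(1/k)$. Each of the last $\ell^3$ distances is at least $n^{-11}$.

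## 3. Proof of Lemma 2.2: Opening

In Sections 3–5, $n-2-T\le m\le n-2$. Put $N=n+\lceil\alpha\ell^3\rceil$ and choose $J$ with $N\le2^J<2N$.

Start with an $N$ by $N$ sign matrix, whose rows and columns we call *genuine* lines. Adjoin the following *auxiliary* lines.

- The rows $2e_1^T,2e_2^T,\dots$.
- Independent columns of each *level* $0\le j<J$. A column of level $j$ is twice a sum of $2^j$ independent vectors $\pm e_i$, with uniform sign and uniform $i\in[N]$.

Where two auxiliary lines meet, the entry is zero. The array has rank one modulo $2$, so its $s$ by $s$ minors are divisible by $2^{s-1}$. Its law is invariant under permutations and sign changes of genuine lines, with the auxiliary rows carried along. Any global sign that this puts on the minors can be cancelled by negating a row.

Declare the first $m_1$ genuine rows and the first $m_2$ genuine columns *common*. Declare some further lines *optional*, including at least two genuine rows and two genuine columns. The vector $\mathbf k$ records how many optional lines there are of each type: genuine row, auxiliary row, genuine column, and auxiliary column of each level. There will be $O(\alpha\ell^2)$ rows and $O(\beta\ell^2)$ columns of each type, and $|\mathbf k|$ is the total.

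The *state* $\Sigma(m_1,m_2;\mathbf k)$ is the list of all square minors that use every common line and some optional lines. We use the *square* state $\Sigma(m,m;\mathbf k)$ and the *wide* state $\Sigma(m,m+1;\mathbf k)$.

Consider the space of column vectors, indexed by the common and optional rows, modulo the common columns. Let $d$ be its dimension. The optional columns and the unit vectors of the optional rows form a configuration in this space. Up to fixed signs, $\Sigma$ is the list of its $d$ by $d$ determinants for the volume form $\det(\text{common columns},\cdot)$.

Choose a basis from the configuration whose determinant is a genuine minor $\det M$. For a square state we take the unit vectors, so that $M$ is the common block. Let $y(t)\in\mathbf Q^d$ be the coordinate vector of a column $t$. The map $y$ is linear, and making $t$ optional adds exactly the information $y(t)$ to $\Sigma$.

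The same description applies to rows. We test columns against square states, where $d=O(\alpha\ell^2)$. We test rows against wide or square states, where $d=O(\beta\ell^3)$. A *test* is a random integer vector with entries $n^{O(1)}$. Very likely $|y(t)|\le n^{O(1)}$ for every test.

**Lemma 3.1.** *Let $t$ be a test.*

*(a) $H(y(t)\mid\Sigma)\le L_m+O(d\ell)$.*

*(b) In a square state, let $y_0(t)$ consist of one or two coordinates of $y(t)$ that belong to genuine lines. Then $H(y(t)\mid y_0(t),\Sigma)=O(d\ell)$.*

*(c) In a square state, $H(\Sigma)\le|\mathbf k|L_m+\ell^{O(1)}\alpha\beta$.*

*Proof.* We treat columns; rows are the same. Let $\Lambda\supset\mathbf Z^d$ be the image under $y$ of all integer vectors, and let $\Lambda_\Sigma$ be the lattice spanned by the configuration. Let $G$ be the greatest common divisor of the maximal minors of the common columns. It is a multiple of $2^{m-1}$, and
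$$[\Lambda:\mathbf Z^d]=|\det M|/G,\qquad[\Lambda:\Lambda_\Sigma]=\gcd(\Sigma)/G.$$
Put $g_\Sigma=2^{1-m}\gcd(\Sigma)$. The state contains two genuine minors that differ in one line, so $\mathbf E\log g_\Sigma=O(1)$ by Lemma 2.4.

The lattice $g_\Sigma^{-1}\Lambda_\Sigma$ is determined by $\Sigma$, contains $\Lambda$, and is contained in $g_\Sigma^{-1}\Lambda$. So $y(t)$ has at most $n^{O(d)}g_\Sigma^d\,2^{-m}|\det M|$ possible values. With (2.1) this gives (a).

For (b), let $R_0$ be the common columns restricted to the common rows and the retained genuine rows. Let $\Lambda'$ be the part of $\Lambda$ on which the retained coordinates vanish. The index in $\Lambda'$ of its integer points is $2^{m-1}g(R_0^T)/G\le g(R_0^T)$. Two candidates for $y(t)$ with the same $y_0(t)$ differ by an element of $g_\Sigma^{-1}\Lambda'$. Hence there are at most $n^{O(d)}g_\Sigma^d\,g(R_0^T)$ candidates, and Lemma 2.4 applies.

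For (c) we count lattices, in the manner of Schmidt [19]. In the row description, $\xi:=2^{1-m}\Sigma$ is a decomposable integer vector in $\bigwedge^d\mathbf Z^{|\mathbf k|}$ with $d\lesssim\beta$. By lattice reduction, $\xi=b_1\wedge\dots\wedge b_d$ with integer vectors satisfying $\prod|b_i|\le d^{O(d)}|\xi|$. Given the dyadic sizes of the $b_i$, there are at most $(d^{O(d)}|\xi|)^{|\mathbf k|}$ choices. Expanding auxiliary lines into unit vectors shows that every minor has second moment at most $n^{O(d)}m!$. So $\mathbf E\log|\xi|\le L_m+O(d\ell)$, and (c) follows. ∎

For a test $t$ define its *deficiency*
$$\delta_t:=L_m+\Phi-H(y(t)\mid\Sigma),$$
where $\Phi=\Phi_{\rm col}:=\alpha\ell^5$ for columns and $\Phi=\Phi_{\rm row}:=\beta\ell^5$ for rows. It is nonnegative by Lemma 3.1(a). The deficiency of a column test increases when columns are made optional, and likewise for rows.

Write $\delta_f$ when $t$ is a fresh genuine line. Write $\delta_e$ when $t$ is the unit vector at a common position not occupied by an auxiliary row. A fresh auxiliary row also has deficiency $\delta_e$. The *gain* is
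$$\gamma:=\delta_e-\delta_f.$$
We denote it by $\gamma_m^{\rm col}$ for columns in $\Sigma(m,m;\mathbf k)$, and by $\gamma_m^{\rm row}$ for rows in $\Sigma(m,m+1;\mathbf k)$.

Let $P_m$ be the entropy of $\Sigma(m,m;\mathbf k)$ with one more optional genuine column. Let $W_{m+1}$ be the entropy of $\Sigma(m,m+1;\mathbf k)$ with one more optional genuine row. A minor that omits column $m+1$ equals, up to sign, the minor that contains this column and the extra row $e_{m+1}^T$. Thus $P_m$ is also the entropy of the wide state together with a unit row test. This observation and its transpose give the exact identities
$$W_{m+1}-P_m=\gamma_m^{\rm row},\qquad P_{m+1}-W_{m+1}=\gamma_{m+1}^{\rm col}.\tag{3.1}$$

## 4. Proof of Lemma 2.2: Mid game

We now choose $\mathbf k$ at random, with independent entries. Each entry takes the value $k\in[2,K\ell^2]$ with probability proportional to $e^{-k/K}$. Here $K=\alpha$ for the row types and $K=\beta$ for the column types. A bar denotes the average over $\mathbf k$.

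Let $0\le F\le n^3$, and let $F^+$ be its value after $i=O(\ell)$ lines of one type are added. Then
$$\overline{F^+-F}\le(2i/K)\overline F+o(1).\tag{4.1}$$
The mutual information, given $\Sigma$, between $y(t)$ and $i$ fresh lines on the same side is the increase in $\delta_t$ caused by making those lines optional. By (4.1), its average is at most $(2i/K)\bar\delta_t+o(1)$.

**Lemma 4.1 (The gain controls the deficiency).** *For columns in a square state, and for rows in a wide state,*
$$\bar\delta_f+\bar\delta_e\le C\ell\,(\bar\gamma+\Phi).$$
*In particular, $\bar\gamma+\Phi\ge0$.*

*Proof.* All entropies are conditional on $\Sigma$. Fix a common position $i$ as in the definition of $\delta_e$, and put $E=y(2e_i)$ and $r=\lceil5\log_2n\rceil$.

Take $r+3$ fresh genuine lines, and multiply each by its own $i$th entry. Call their images under $y$
$$A,\ A',\ A'',\ A_1,\dots,A_r.$$
The removed signs are independent and uniform, so removing them changes joint entropies by $O(\ell)$. Put $H_0=H(A)$.

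Let $\kappa\geq 0$ bound three quantities: the total correlation of these variables (the sum of their entropies minus their joint entropy), $I(E;A,A')$, and $\log2$. By (4.1), we may take
$$\bar\kappa\lesssim1+(\bar\delta_f+\bar\delta_e)/\beta.$$

We use submodularity in the following form: if each of $U$ and $V$ determines $W$, then $H(U,V)+H(W)\le H(U)+H(V)$.

The variable $A-E$ comes from changing the $i$th entry to $-1$, so it has the law of $-A$. Each of the pairs $(A,A')$ and $(A-E,A'-E)$ determines $A-A'$. Therefore
$$H(A-A')\le2H_0-H(E\mid A,A')\le H_0+\gamma+\kappa.$$
Also $H(A-A')\ge H_0-\kappa$. Hence $\eta:=\gamma+3\kappa$ is at least $\kappa$.

Let $U,Y,V$ be functions of disjoint groups of our variables. Then
$$H(U+V)-\kappa\le H(U+Y+V)\le H(U+Y)+H(Y+V)-H(Y)+\kappa.\tag{4.2}$$
For the first inequality, condition on $Y$. For the second, apply submodularity to $(U+Y,V)$ and $(U,Y+V)$.

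Applying (4.2) to $(A,-A',A'')$ gives $H(A+A'')\le H_0+O(\eta)$. Applying it to $(A,A',A'')$ then gives $H(A+A'+A'')\le H_0+O(\eta)$. Each of the pairs $(A,A')$ and $(A+A'+A'',A'-A'')$ determines $A+2A'$, and together they determine $A''$. So $H(A+2A')\le H_0+O(\eta)$. One more use of (4.2) gives
$$H(A+A'+2A'')\le H_0+O(\eta).$$

Put $S_r=A_r$ and $S_j=A_j+2S_{j+1}$. Apply (4.2) with $U=A+A_j$, $Y=2A'$ and $V=2S_{j+1}$. Multiplication by $2$ preserves entropy, so
$$H(A+S_j)\le H(A+S_{j+1})+O(\eta).$$
It follows that
$$H(S_1)\le H_0+C\ell\eta.\tag{4.3}$$

We now bound $H(S_1)$ from below. Given $\Sigma$, the variable $S_1$ determines a genuine-size minor $w\cdot t$. Here $w$ is the cofactor vector of an $m$ by $m+1$ sign matrix or its transpose, and $t$ is the combination of lines that defines $S_1$. At the cost of $O(\ell)$ in entropy, we may let the $i$th coordinate of $t$ vary like the others. Then $t$ is uniform on a translate of $2\{0,\dots,B-1\}^{m+1}$, where $B=2^r\ge n^5$.

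Let $w_0$ be the primitive vector parallel to $w$. The integer vectors orthogonal to $w_0$ form a lattice of covolume $|w_0|$. This lattice contains $m$ independent sign vectors, so its Voronoi cell has diameter at most $n^2$. Comparing volumes, a hyperplane orthogonal to $w$ contains $O(\sqrt nB^m/|w_0|)$ points of the box. Thus $w\cdot t$ has entropy at least $\log|w_0|$ given $w$. By (2.1) and Lemma 2.4,
$$H(S_1)\ge L_m-O(\ell^4).$$

Since $H_0\le L_m+\Phi-\delta_f$, comparison with (4.3) gives
$$\delta_f\le\Phi+O(\ell^4)+C\ell(\gamma+3\kappa).$$
Now use $\delta_e=\delta_f+\gamma$, average over $\mathbf k$, and absorb the contribution of $\bar\kappa$ into the left side. ∎

Lemma 4.1 also controls the auxiliary columns. The row chosen by a column of level zero is common with probability at least $1-2T/n$. So its deficiency is at most $\delta_e+O(T\ell)$.

A column of level $j+1$ is the sum of two columns of level $j$. Conditioning on one of them and using (4.1), the average deficiency grows by a factor of at most $1+2/\beta$ from each level to the next, up to an additive $o(1)$. Hence every type of column test, and the unit test, satisfies
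$$\bar\delta_t\lesssim\bar\gamma^{\rm col}+\Phi_{\rm col}+T.\tag{4.4}$$

## 5. Proof of Lemma 2.2: End game

Part of the gain has a simple cause: a sign vector is longer than a unit vector. For columns this part has order $\alpha\ell$, which is too large to treat as an error. We account for it precisely. This is the purpose of the auxiliary columns.

**Lemma 5.1 (Gain due to length).** *With $d$ the number of optional rows,*
$$\bar\gamma^{\rm col}\ge\frac{\bar d}2\log\frac N4-\ell^{O(1)}\beta.$$

*Proof.* Let $\mathsf h$ denote differential entropy conditional on $\Sigma$. Let $U$ be an independent Gaussian vector with covariance $n^{-C}I$, where $C$ is a large constant. Let $c$ be a fresh genuine column and put $E=y(2e_i)$.

For a discrete variable $Y$ we have
$$H(Y\mid\Sigma)=\mathsf h(Y+2U)-\mathsf h(2U)+H(Y\mid Y+2U,\Sigma).$$
For $Y=y(c)$, condition the last term on $c_i=-1$; by symmetry, the two signs give the same value. Then $Y=A-E$, in the notation of Lemma 4.1. Conditioning further on $A$ shows that this term is at least $H(E\mid E+2U,\Sigma)-I(E;A\mid\Sigma)$. Therefore
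$$\gamma^{\rm col}\ge\mathsf h(y(c)+2U)-\mathsf h(E+2U)-I(E;A\mid\Sigma).\tag{5.1}$$

For $0\le j\le J$, let $Y_j$ be $2^{-j/2}$ times the image under $y$ of a sum of $2^j$ fresh random vectors $\pm e_i$, $i\in[N]$. Put $\mathsf h_j=\mathsf h(Y_j+U)$.

Take two fresh copies of $Y_j+U$. Rotating the pair by $\pi/4$ preserves joint entropy. By sign symmetry, each rotated variable has the conditional law of $Y_{j+1}+U$. Subadditivity gives
$$2\mathsf h_{j+1}\ge2\mathsf h_j-I(Y_j+U;Y_j'\mid\Sigma).$$
The last term is the decrease in $\mathsf h_j$ when one more column of level $j$ is made optional. Since $|\mathsf h_j|=O(d\ell)$, inequality (4.1) bounds its average by $\ell^{O(1)}\alpha/\beta$. As $\alpha/\beta=\beta$,
$$\bar{\mathsf h}_J\ge\bar{\mathsf h}_0-\ell^{O(1)}\beta.\tag{5.2}$$

To identify the two ends we use continuity of entropy. Consider two vectors of length $n^{O(1)}$, each perturbed by Gaussian noise of covariance $n^{\pm O(1)}I$. If their conditional laws are within $\varepsilon$ in total variation on average, their entropies differ by $O(\varepsilon d\log(n/\varepsilon))$. Indeed, remove the common part of the two laws. The normalized remainders have densities at most $n^{O(d)}/\varepsilon$ and second moments at most $n^{O(1)}/\varepsilon$.

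The row chosen by $Y_0$ is common except with probability $2T/n$. Hence
$$\mathsf h_0\ge\mathsf h(y(e_i)+U)-o(1)=\mathsf h(E+2U)-d\log2-o(1).\tag{5.3}$$

Next restrict $y$ to vectors supported on genuine rows. It annihilates the common columns that do not meet the nonzero entry of an optional auxiliary row. These columns form a sign matrix with left kernel of dimension $d$. The remaining common columns and the unit vectors of the genuine optional rows are sent to nonzero multiples of the coordinate vectors.

Thus $y=BV^T$, where $V$ is an orthonormal basis of that kernel and the singular values of $B$ are $n^{\pm O(1)}$. By Lemma 2.5, both $y(c)+2U$ and $\sqrt N(Y_J+U)$ are within $O(n^{-0.02})$ of $\mathbf N(0,BB^T)$, conditionally on all existing lines. So
$$\mathsf h(y(c)+2U)=\mathsf h_J+\frac d2\log N+o(1).\tag{5.4}$$

Combine (5.1)–(5.4). By (4.1) and Lemma 4.1, the average of $I(E;A\mid\Sigma)$ is $\lesssim1+(\bar\gamma^{\rm col}+\Phi_{\rm col})/\beta$. Moving the term containing $\bar\gamma^{\rm col}$ to the left proves the lemma. ∎

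Define the total deficiency and the two excess gains by
$$\Delta_m:=\overline{(|\mathbf k|+1)L_m-P_m},\qquad u:=\bar\gamma_m^{\rm row}+\Phi_{\rm row},\qquad v:=\bar\gamma_{m+1}^{\rm col}-\frac{\bar d}2\log\frac N4+\ell^C\beta.$$
For a suitable constant $C$, both $u$ and $v$ are nonnegative. We have $L_{m+1}-L_m\le\frac12\log(N/4)$, and there are $\lesssim\beta$ optional columns. So (3.1) gives
$$\Delta_{m+1}\le\Delta_m-u-v+\ell^{O(1)}\beta.\tag{5.5}$$

We claim that
$$\Delta_m\lesssim\alpha u+\beta v+\beta T.\tag{5.6}$$
Since $P_m=W_{m+1}-\gamma_m^{\rm row}$, it suffices to bound $W_{m+1}$ from below.

Begin with the wide state that has all the optional columns but only two optional rows, the genuine rows $m+1$ and $m+2$. Add the other rows one at a time. By monotonicity of the deficiency, each adds at least $L_m-\delta_f-\delta_e$. By Lemma 4.1, the total loss is $\lesssim\alpha u$ on average.

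The initial state consists of the numbers $w\cdot t$. Here $w$ is the cofactor vector of the first $m+2$ rows and $m+1$ columns, and $t$ ranges over $e_{m+2}$, the optional columns, and $e_{m+1}$.

Compare it with $\Sigma'=\Sigma(m+1,m+1;\mathbf k)$, in which row $m+2$ is optional. This state determines $w\cdot e_{m+2}$ and the values at its optional columns. For a new test $t$, the number $w\cdot t$ is $\pm w\cdot e_{m+2}$ times one coordinate of $y(t)$. Lemma 3.1(b) therefore gives
$$H(w\cdot t\mid\Sigma')\ge L_m-\delta_t.$$
Expose the numbers $w\cdot t$ in the order listed. Each adds at least $L_m-\delta_t$ for its type of test. For the first number, we use that it has the law of $\pm w\cdot e_{m+1}$. By (4.4), the total loss is $\lesssim\beta(v+T)$ on average. This proves (5.6).

Together, (5.5) and (5.6) give
$$\Delta_{m+1}\le\Big(1-\frac1{\alpha\ell^{O(1)}}\Big)\Delta_m+\ell^{O(1)}\frac{\beta T}\alpha.$$
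Initially $\Delta_m\le n^2$. After $T$ steps we obtain $\Delta_{n-2}\lesssim\beta T$.

Take $m=n-2$. By Lemma 3.1(c), the quantity $(|\mathbf k|+1)L_m-P_m$ becomes nonnegative after adding $\ell^{O(1)}\alpha\beta$. Apply (4.1) to it, with one more auxiliary row. In the square state defining $P_m$, a unit row test then satisfies
$$\overline{L_m-H(y(e_j)\mid\Sigma)}\lesssim\beta T/\alpha\le\alpha^{0.6}.$$
The quantity being averaged is at least $-\Phi_{\rm row}$. With probability at least $1/3$ there are at least $\alpha$ auxiliary rows. So the same bound holds, up to a constant, for one such $\mathbf k$.

By Lemma 3.1(b), keeping only the coordinates of columns $n-1$ and $n$ loses $\lesssim\beta$. After relabelling these columns as $1$ and $2$, the two coordinates are $z(e_j)/\omega(e_1,e_2)$, up to order and sign. The state determines $\omega(e_1,e_2)$ and the values of $z$ at the earlier unit vectors. Dropping the rest of the conditioning proves Lemma 2.2. ∎

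## 6. Proof of Theorem 2.1

We write $D_n$ as a bilinear form in the last two rows, and split off pieces of these rows that are almost independent and spread out. Fourier analysis then applies.

**Coordinates.** Put $\Lambda=z(\mathbf Z^n)$, $x_0=\omega(e_1,e_2)$ and $g=g(R)$. Since $\det(z(s),z(t))=\pm x_0\omega(s,t)$, the lattice $\Lambda$ has covolume $g|x_0|$.

The lattice spanned by $z(e_1),z(e_2),z(e_3)$ has index at most $\gcd(x_0,\omega(e_1,e_3))$ in $\Lambda$. A plane lattice has at most $i^2$ superlattices of index $i$. By Lemma 2.4, $\Lambda$ has entropy $O(1)$ given these three vectors. Let $\mathcal F_0$ consist of them and $\Lambda$.

Very likely $|z(t)|\le\rho:=n^{10}e^L$ for all $t\in[-1,1]^n$. Choose a reduced basis of $\Lambda$, and let $u(t)$ be the coordinates of $z(t)$. Then
$$\omega(s,t)=\pm g\det(u(s),u(t)).$$
For $t\in[-1,1]^n$, the vector $u(t)$ lies in a box $|u_i|\le N_i$ determined by $\mathcal F_0$, with $N_1N_2\asymp\rho^2/(g|x_0|)$.

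Each coordinate $u_i$ is given by a nonzero vector of $\mathcal K$ of length at most $\sqrt nN_i$. By Lemma 2.3(a) and (2.1),
$$N_i\ge Q/\sqrt n,\qquad N_1N_2\ge e^L/g,\qquad\mathbf E\log(N_1N_2)\le L+O(\ell^4).\tag{6.1}$$
If $X$ is a sign vector, $X/2$ differs from an integer vector by half the first row of $R$. So $u(X/2)\in\mathbf Z^2$.

**Blocks and their entropy.** Let $r$ be an even integer with $r\asymp\alpha/\ell^2$. Fix disjoint sets $I_1,\dots,I_r$ in the second half of $[n]$, of equal even size $\asymp n/r$. Let $X,X'$ be independent sign vectors, and let $J_b,J_b'$ be independent uniform subsets of $I_b$. Put
$$B_b=u(X1_{J_b}),\qquad B_b'=u(X'1_{J_b'}).$$
Let $\mathbf Y$ be the list of the $\nu=2r+2$ vectors $u(X/2),u(X'/2),B_b,B_b'$, and let $\mathcal T$ be the collection of all the signs and subsets. We claim that
$$H(\mathbf Y\mid\mathcal F_0)\ge\nu\big(L-O(\alpha^{0.7})\big).\tag{6.2}$$

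Assign a different coordinate $i>3$ to each member of $\mathbf Y$. For $B_b$ and $B_b'$, choose it in $I_b$ and toggle its membership in the subset. For the other two members, choose it outside all blocks and flip the sign.

This operation preserves the law of $\mathcal T$. It changes $\mathbf Y$ by the list $\mathbf E_1$ of the corresponding vectors $u(e_i)$, up to signs determined by $\mathcal T$. Hence, for any function $\mathcal H$ of $R$ that includes $\mathcal F_0$,
$$2H(\mathbf Y\mid\mathcal H,\mathcal T)\ge H(\mathbf E_1\mid\mathcal H)+H(\mathbf Y\mid\mathcal H,\mathbf E_1,\mathcal T).$$
Repeat this $\lceil10\ell\rceil$ times, with new coordinates each time. Fewer than $\alpha$ coordinates are used. By Lemma 2.2 and symmetry, each new list has conditional entropy at least $\nu(L-O(\alpha^{0.7}))$. Summing the geometric series gives (6.2).

Let $\mathcal P_j$ consist of $\mathcal F_0$, $u(X/2)$, $u(X'/2)$ and the first $j$ pairs $(B_b,B_b')$. The pairs are exchangeable given $\mathcal P_0$, so
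$$\eta_j:=H(B_{j+1},B_{j+1}'\mid\mathcal P_j)$$
is decreasing. By (6.1), every member of $\mathbf Y$ has entropy at most $L+O(\ell^4)$ given $\mathcal F_0$. With (6.2), this gives
$$2L-O(\alpha^{0.7})\le\eta_{r/2}\le\eta_0\le2L+O(\ell^4).$$
So some $j\le r/2-3$ has $\eta_j-\eta_{j+3}=O(\alpha^{0.7}/r)=o(1)$.

Put $\mathcal P=\mathcal P_j$, and renumber the next four blocks as $1,2,3,4$. By Pinsker's inequality, the conditional law of $(B_1,B_2,B_3,B_4')$ is on average within $o(1)$ of the product of its marginals. Each marginal has conditional entropy at least $L-O(\alpha^{0.7})$.

Flip $X$ on $J_1\cup J_2\cup J_3$ and flip $X'$ on $J_4'$. The resulting rows are again independent sign vectors, and we take them as the last two rows of $A_n$. Then
$$D_n=\pm g\det\big(u(X/2)-B_1-B_2-B_3,\ Y\big),\qquad Y:=u(X'/2)-B_4'.\tag{6.3}$$

**Trimming.** Put $\Gamma=\exp(\alpha^{0.8})$ and $Q_1=\exp(\alpha^{0.9})$. Let $p$ be the conditional law of $B_1$, $B_2$ or $Y$. At a random point drawn from $p$, the quantity $\log(N_1N_2p)$ has mean $O(\alpha^{0.7})$, and its negative part has mean $O(1)$. We may therefore restrict these three laws to points of the box with
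$$p\le\Gamma/(N_1N_2),\tag{6.4}$$
losing mass $o(1)$ on average. We restrict $Y$ further by
$$\max_i|Y_i|/N_i\ge1/\Gamma,\qquad g\gcd(Y_1,Y_2)\le q_0.\tag{6.5}$$
The first condition costs $O(1/\Gamma)$, by (6.4). The product in the second is $g(R')$, where $R'$ consists of $R$ and the flipped row $X'$. By Lemma 2.4, this condition costs $O(1/\log q_0)$.

For $B_3$ we use the measure $\mathbf P(B_3\in\cdot\,,\mathcal G\mid\mathcal P)$. Here $\mathcal G$ is the event that the very likely properties of $R$ hold and that
$$\sum_{i\in I_3}\|a_i/q+\kappa_i\|^2\ge n^{0.05}\tag{6.6}$$
for all $q\le e^\alpha$, $a\in\mathcal K\setminus q\mathcal K$, and $\kappa\in\ker R$ with $|\kappa|\le e^\alpha$.

This event is very likely. By symmetry, $I_3$ may be regarded as a random set of density at least $n^{-0.002}$. For one vector, Lemma 2.3(b) and Chernoff's bound give twice the right side of (6.6), except with probability $\exp(-n^{0.05})$. Modulo $\mathbf Z^n$, the vectors in question have a $1/n$-net of size $e^{O(\alpha)}$.

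Fix a value of $\mathcal P$ for which the first two bounds in (6.1) hold. Let $\varphi$ be the law of (6.3) under the product of the four trimmed measures. It remains to show that
$$\sum_x|\varphi(x)-\varphi(x-h)|=o(1).$$

**Fourier analysis.** By (6.5), a line parallel to $Y$ contains $O(q_0\Gamma)$ integer points of the box. By (6.4), the measures of $\det(B_1,Y)$ and $\det(B_2,Y)$ have atoms $O(q_0\Gamma^2/(N_1N_2))$. Parseval's identity and the Cauchy–Schwarz inequality give
$$\int_0^1|\hat\varphi(\theta)|\,d\theta=O\big(q_0\Gamma^2/(N_1N_2)\big).$$
The measure $\varphi$ and its shift are supported on $O(q_0N_1N_2)$ points. Hence
$$\Big(\sum_x|\varphi(x)-\varphi(x-h)|\Big)^2\le O(q_0^2\Gamma^2)\,\sup_\theta|\hat\varphi(\theta)|\,|1-e(\theta h)|.\tag{6.7}$$

By Dirichlet's theorem, write $g\theta=b/q+\varepsilon$, where $(b,q)=1$, $q\le N_1N_2/Q_1$ and $|\varepsilon|\le Q_1/(qN_1N_2)$. There are three cases.

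*Case 1: $q>Q_1$.* Vinogradov's bilinear estimate [6, Chapter 13] says that the matrix $(e(g\theta st))_{|s|\le N_1,|t|\le N_2}$ has squared operator norm
$$O\big((N_1N_2/q+N_1+N_2+q)\log2q\big).$$
The kernel $e(g\theta\det(B_1,Y))$ is the tensor product of this matrix and its adjoint. Fixing $B_2,B_3$ and using (6.4), we get $|\hat\varphi(\theta)|\le n^3\Gamma/Q_1$.

*Case 2: $q\le Q_1$ and $qg\le q_0$.* Then $qg$ divides $h$. By (6.1), $|1-e(\theta h)|=O(q_0Q_1e^{-\alpha})$.

*Case 3: $q\le Q_1$ and $qg>q_0$.* Fix $Y$ satisfying (6.5), so that $q\nmid\gcd(Y_1,Y_2)$. The form $t\mapsto\det(u(t),Y)$ is given by a vector $w\in\mathcal K$, with $bw\notin q\mathcal K$ and $|\varepsilon w|\le2\sqrt nQ_1\le e^\alpha$. Given everything except $J_3$, the relevant Fourier coefficient of $B_3$ has modulus
$$\prod_{i\in I_3}|\cos\pi(bw_i/q+\varepsilon w_i)|.$$
On $\mathcal G$ this is $\exp(-\Omega(n^{0.05}))$, by (6.6). The same bound follows for $|\hat\varphi(\theta)|$.

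In every case the right side of (6.7) tends to zero. ∎

## 7. Deduction of Theorem 1.1 from Theorem 2.1

Fix $q_0$ and put $q=q_0!$. Let $U$ be an independent uniform variable on $[0,q\lfloor e^{L-\alpha}/q\rfloor)$. Let $D_n^*$ be the largest integer at most $D_n+U$ that is congruent to $D_n$ modulo $q$. By Theorem 2.1,
$$d_{TV}(D_n,D_n^*)=O(1/\log q_0)+o(1).$$
The variable $D_n^*$ is a function of the pair $(D_n\bmod q,\ D_n+U)$, whose law we now find.

Put $k=\lfloor\beta\rfloor$. Let $R$ now denote the first $n-k$ rows, and let $X_1,\dots,X_k$ be the remaining rows. By Lemma 2.4, $g(R)=1$ with probability $1-o(1)$. In that case, for suitably oriented bases,
$$D_n=\det(a_i\cdot X_j/2)_{i,j\le k}=\Omega\det(V^TX_1,\dots,V^TX_k),\qquad\Omega:=2^{1-n}\det(RR^T)^{1/2}.$$
By (1.1), the identity $\mathbf E\det(RR^T)=n!/k!$, and Hadamard's inequality, $\Omega=e^{L+o(\alpha)}$ with probability $1-o(1)$.

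Add Gaussian noise of standard deviation $e^{-2\alpha}$ to each $V^TX_j$. This changes $D_n$ by $o(e^{L-\alpha})$ with probability $1-o(1)$, which $U$ absorbs in total variation.

By Lemma 2.5(b), our pair is therefore within $o(1)$ of $(\xi,\ \Omega\det G+U)$. Here $G$ is a $k$ by $k$ Gaussian matrix, $\xi$ is the determinant of a uniform $k$ by $k$ matrix modulo $q$, and $\xi,G,\Omega$ are independent. We may drop $U$. Indeed, $U/\Omega\le e^{-\alpha/2}$ with probability $1-o(1)$, and $\det G$ is a standard Gaussian times an independent factor exceeding $1$ with probability $1-o(1)$.

By (1.1), $(\log|\Omega\det G|-\mu_n)/\sigma_n$ converges weakly to $\mathbf N(0,1)$. Its independent summand $\sigma_n^{-1}\log|\det G|$ has a log-concave density, being a sum of logarithms of independent chi variables. The variance of this summand is bounded below, because $\log k\asymp\log n$.

Thus a shift by $s$ changes the law by $O(|s|)$ in total variation, uniformly in $n$. The weak convergence therefore holds in total variation. By symmetry of the sign, $\Omega\det G$ is within $o(1)$ of the law with density $f_n$. Since $f_n$ has total variation $o(1)$ as a function,
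$$\sum_{x\ne0}\big|\mathbf P(D_n^*=x)-S_q(x)f_n(x)\big|\to0,\qquad S_q(x):=q\lim_{k\to\infty}\mathbf P(\xi\equiv x).$$

For a Haar matrix over $\mathbf Z_p$ of size tending to infinity, the determinant has valuation $e$ with limiting probability $p^{-e}\prod_{i>e}(1-p^{-i})$ [3]. Its unit part is uniform. Its density with respect to Haar measure is consequently
$$\prod_{i\ge2}(1-p^{-i})\prod_{i=1}^e(1-p^{-i})^{-1}.$$
The product of these densities over all primes is $S$. So $S_q$ is the conditional expectation of $S$ on $\widehat{\mathbf Z}$, given the residue modulo $q$.

Write $S(x)=\sum_{d\mid x}s(d)$. Then $s\ge0$ and $\sum_ds(d)/d=1$. Let $S^0$ be the part of the sum with $d\le q_0$, and put $\varepsilon=\sum_{d>q_0}s(d)/d$. The function $S_q-S^0$ is nonnegative and periodic, with mean $\varepsilon$. The function $S-S^0$ is nonnegative, and its sum over $[1,X]$ is at most $\varepsilon X$.

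Since $\sum_j2^j\sup_{[2^j,2^{j+1}]}f_n=O(1)$, we obtain
$$\sum_{x\ne0}|S_q(x)-S(x)|f_n(x)=O(\varepsilon)+o(1).$$
Letting $n\to\infty$ and then $q_0\to\infty$ proves Theorem 1.1. ∎

*Proof of Corollary 1.2.* Replace $S$ by $S^0$, with error $O(\varepsilon)$. The mass of $f_n$ escapes to infinity and $\int|xf_n'(x)|\,dx=O(1)$. Partial summation gives $\sum_{x\ge1}2f_n(dx)F(dx)\to M/d$ for each $d$. Sum against $s(d)$ and let $q_0\to\infty$. The last two examples use the prime number theorem and Dickman's theorem. ∎

## Appendix: The kernel of a sign matrix

We use Odlyzko's bound: a sign vector lies in a given subspace of codimension $j$ with probability at most $2^{-j}$, over any field of odd characteristic. For uniform $0/1$ vectors it holds over every field.

### Proof of Lemma 2.3

Let $r_1,r_2,\dots$ be the rows of $R$. Call a vector *sparse* if it has fewer than $n^{0.9}$ nonzero entries. With probability $1-e^{-\Omega(n)}$, $R$ has norm $O(\sqrt n)$ and the following three statements hold.

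- **(i)** Every sparse $v$ satisfies $|Rv|\ge c\sqrt n|v|$.
- **(ii)** Let $v$ be a sparse integer vector with $|v|\le Q^3$, let $q\le Q$, and let $\tau\in\{0,n\}$. If every $(r_i-r_1)\cdot v$ is within $\tau$ of $2q\mathbf Z$, then every entry of $v$ is within $\tau$ of $q\mathbf Z$.
- **(iii)** Let $v$ be an integer vector with $|v|\le Q^3$. If $|Rv-tz|\le n^{0.54}$ for a real $t$ and an integer vector $z$ with $|z|\le n^{0.54}$, then $v$ is sparse.

Statement (i) is the usual bound for compressible vectors [16]. For (ii), if some entry of $v$ violates the conclusion, each row after the first satisfies the hypothesis with probability at most $1/2$. There are only $Q^{O(n^{0.9})}$ choices of $v$ and $q$.

For (iii), let $v$ be nonsparse, with entries of moduli $\lambda_1\ge\lambda_2\ge\cdots$. Some $j\le n^{0.9}/2$ has $\lambda_{j+\lceil n^{0.6}\rceil}\ge\lambda_j/2$. Let $v'$ be $v$ with its $j$ largest entries replaced by zero. Let $s$ be the least number at least $1/(2\lambda_j)$ with $\|sv'\|\le n^{0.1}$. Then $s\le1$ and $B:=s|v'|\ge n^{0.3}/4$.

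For $0\le\theta<1$, either $\|\theta sv'\|=\theta B$ or $\|\theta sv'\|>n^{0.1}$. By Esseen's inequality, $X\cdot sv$ lies in any given unit interval with probability $O(1/B)$. Tensorization [16] gives, for every $b$,
$$\mathbf P(|R(sv)-b|\le Cn^{0.6})\le(C'n^{0.1}/B)^{n'-k}.$$

Classify the triples $(v,t,z)$ by the following data: the dyadic size of $B$; the positions and values of the $j$ largest entries; $s$ to precision $Q^{-4}$; $st$ to precision $1/n$; the nearest integer vector to $sv'$; and $z$. We may assume $|t|\le Q^4$. For a given size of $B$, the number of classes is at most
$$Q^{O(n^{0.9})}(C+CB/\sqrt n)^{n'}(Cn^{0.04})^{n'}.$$
If one member of a class satisfies the hypothesis of (iii), a fixed representative satisfies $|R(sv)-stz|\le Cn^{0.6}$. The union bound gives probability at most $(Cn^{-0.16})^{n'}$. This proves (iii).

*Part (d).* Deleting rows enlarges the kernel, so take $k=\lceil\sqrt n\rceil$. Let $c$ be column $i$, let $R'$ be the remaining matrix, and put $B=(R'R'^T)^{-1}$. The $i$th diagonal entry of the projection onto $\ker R$ is $1/(1+c^TBc)$.

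The trace of $B$ is the sum of the inverse squared distances from each row of $R'$ to the span of the others. Except with probability $e^{-\Omega(k)}$, it is at least $\Omega(n/k)$ by [18], and $B$ has norm $O(n/k^2)$ by [17]. The Hanson–Wright inequality [18] gives $c^TBc=\Omega(n/k)$ with the same probability. This proves (d).

*Part (a).* Suppose $\|\kappa\|\le n^{0.03}$, and let $v$ be the nearest integer vector. Then $|Rv|=O(n^{0.53})$. By (iii) and (i), $|v|=O(n^{0.03})$. By (d), all entries of $\kappa$ are less than $1/2$ in modulus, so $\|\kappa\|=|\kappa|$.

*Part (b).* Suppose $a/q+\kappa=y+u$, with $y$ integer and $|u|\le n^{0.03}$. Then $v=a-qy=q(u-\kappa)$ is an integer vector with $Rv=qRu$. The vector $Ru=-Ry$ is integer, of length $O(n^{0.53})$. So $v$ is sparse by (iii). Also $(r_i-r_1)\cdot v=-q(r_i-r_1)\cdot y\in2q\mathbf Z$. By (ii), $q$ divides $v$, and hence $a$. This is a contradiction.

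*Part (c).* By Fourier inversion, the probability is at most $\exp(-\Omega(n^{0.02}))$ plus the density of
$$\mathcal A=\{j\in\mathbf Z/p:\|ja/p\|\le n^{0.01}\}.$$
Suppose this density is at least $n^{-20}$, and put $t=\lfloor\sqrt Q\rfloor$. For some $s$, the set $\{j\in\mathcal A:tj\in\mathcal A+s\}$ has density at least $n^{-40}$. Let $\mathcal B$ be its difference set.

For $j\in\mathcal B$, write $ja/p=y+u$ with $y$ integer and $|u|\le2n^{0.01}$. The vector $tu$ is within $2n^{0.01}$ of an integer vector $v$. By (iii), applied with $z=Ru$, this vector is sparse. Since $(r_i-r_1)\cdot u\in2\mathbf Z$, statement (ii) applies with $q=t$ and $\tau=n$. It gives $\|ja/p\|\le3n^2/t$.

By the Cauchy–Davenport theorem, every residue is a sum of $n^{41}$ elements of $\mathcal B$. So every multiple of $a/p$ is within $o(1)$ of an integer vector. This is impossible, because $a\not\equiv0\pmod p$. ∎

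### Proof of Lemma 2.4

First consider primes $p>Q$. It suffices to treat an $m$ by $m+1$ matrix. Expose its columns one at a time; the first $m$ are very likely independent over $\mathbf Q$. Say that $p$ is *listed* at time $j\le m$ if the first $j$ columns are dependent modulo $p$. Listed primes divide a nonzero minor, so there are at most $n$ of them.

We claim that, very likely, each new column avoids the current span modulo every listed prime. Inductively, this span has dimension $j-1$ and is spanned by $j-1$ of the columns. If its codimension exceeds $n^{0.1}$, use Odlyzko's bound. Otherwise, apply Lemma 2.3(c) to a primitive vector orthogonal to these $j-1$ columns; that lemma holds simultaneously for all the choices of columns. A union bound proves the claim. So the full matrix has rank $m$ modulo every $p>Q$.

For primes $p\le Q$, expose the rows. If the current kernel lattice $\mathcal K$ has rank $j$, the next row $X$ multiplies $g$ by $\gcd\{a\cdot X/2:a\in\mathcal K\}$. For $j>n^{0.1}$, Odlyzko's bound, applied to $(X-r_1)/2$, shows that this factor very likely has no such prime divisor.

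For $j\le n^{0.1}$ and $q\le Q$, Fourier inversion and Lemma 2.3(b) show that $q$ divides the factor with probability at most
$$q^{-j}+\exp(-\Omega(n^{0.06})).$$
Here $j\ge k+1\ge2$. Thus, very likely, no prime power in $(\sqrt Q,Q]$ divides any factor. This also excludes all higher powers of primes $p\le Q$. Hence
$$\mathbf E\log g\le\sum_{j>k}\sum_{q\ge2}q^{-j}\log q+o(1)=O(2^{-k})+o(1).$$

For the last assertion, let $R$ be the common rows and let $a$ generate $\mathcal K$. Then
$$\gcd(x,x')=g(R)\gcd(a\cdot X/2,\ a\cdot X'/2).$$
A prime power $q\le Q$ divides the second factor with probability at most $q^{-2}+\exp(-\Omega(n^{0.06}))$. The at most $2n$ primes above $Q$ that divide $a\cdot X$ are handled by Lemma 2.3(c), applied to $X'$. The same summation completes the proof. ∎

### Proof of Lemma 2.5

Let $f$ be the density of $V^TX+Z$, for either choice of $X$, and put $M=n^{0.02}$. The inequality $|\cos\pi x|\le e^{-c\|x\|^2}$ and Lemma 2.3(a) give
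$$|\hat f(t)|\le\exp(-\Omega(n^{0.04}))\qquad(M\le|t|\le Q).$$
For $|t|>Q$, the noise gives $|\hat f(t)|\le\exp(-|t|^2/(2Q))$.

Fix a Schwartz function on $\mathbf R$ whose Fourier transform equals $1$ on $[-1,1]$. Rescale it to width $1/M$, and let $f_v$ be its convolution with $f$ in the direction of a vector $v$. Fourier inversion bounds $f-f_v$ uniformly by $Q^{O(k)}\exp(-\Omega(n^{0.04}))$. Both functions have mass $O(1/n)$ outside the ball of radius $n^2$. So $f-f_v$ has $L^1$ norm $O(1/n)$.

Shifting $f_v$ by $v$ changes it by $O(M|v|)$ in $L^1$. Consequently, adding Gaussian noise of standard deviation $\tau=n^{-0.05}$ changes $f$ by $O(M\tau\sqrt k+1/n)=O(n^{-0.02})$ in total variation.

A bounded function smoothed by this noise has third directional derivatives $O(\tau^{-3})$. Let $V_i$ be the rows of $V$. Lindeberg's replacement of the independent summands by Gaussians now costs
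$$O\Big(\tau^{-3}\sum_i|V_i|^3\Big)=O(\tau^{-3}kn^{-1/4})=O(n^{-0.09}),$$
by Lemma 2.3(d). The resulting Gaussian is within $O(k\tau^2)$ of the standard one. This proves the first assertion and (a).

For (b), expand the joint law in the characters of $(\mathbf Z/q)^k$. The trivial character gives $f$. For every other character, Lemma 2.3(b) bounds the Fourier transform by $\exp(-\Omega(n^{0.06}))$ on $|t|\le Q$. As above, its contribution has $L^1$ norm $\exp(-\Omega(n^{0.06}))$. There are only $q^k$ characters. ∎
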